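\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{Example}{Example}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sU}{\mathsf U}
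\newcommand{\one}{\mathbf 1}
\newcommand{\wF}{\widehat F}
\newcommand{\wZ}{\widehat Z}
\newcommand{\wcZ}{\widehat{\mathcal Z}}
\newcommand{\wcC}{\widehat{\mathcal C}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Holomorphic Anomaly Equations and Langlands Duality]
{An Edge-Cutting Approach to Holomorphic Anomaly Equations and Langlands Duality in Vafa--Witten Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the S-duality conjecture of Vafa and Witten on rational surfaces, polarized with $K\cdot J<0$, for all classical groups and for $E_6$ and $E_7$. In particular the completed partition functions of $Sp(2r)$ and $SO(2r+1)$ are exchanged by $\tau\mapsto-1/2\tau$. We write the completion as a Gaussian sum over marked Dynkin diagrams and derive a holomorphic anomaly equation by cutting edges. For orbifold Euler characteristics this equation is Langlands self-dual, and its boundary conditions on $\bP^1\times\bP^1$ determine the solution.
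\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Several generating series of enumerative geometry become modular only after non-holomorphic terms are added, and these terms obey a recursion. The best known example is the holomorphic anomaly equation of Gromov--Witten theory \cite{bcov}. Another was found by Vafa and Witten \cite{vw} in their test of the electric-magnetic duality of Montonen and Olive \cite{mo}. To a four-manifold $S$ and a semisimple group $G$ they attach the generating series $Z_G(\tau)$ of Euler characteristics of the moduli spaces of $G$-instantons. Their S-duality conjecture says that $\tau\mapsto-1/\tau$ turns $Z_G$ into the series of the Langlands dual group $G^\vee$. If $G$ is not simply laced the transformation is $\tau\mapsto-1/n\tau$, where $n$ is the lacing number; see Wu \cite{wu}. Kapranov \cite{kap} posed the problem for algebraic $G$-bundles on a projective surface.

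Most of what is known concerns type $A$. For $SU(2)$ on $\bP^2$, the work of Klyachko \cite{kl} and Yoshioka \cite{yo} leads to the series of Hurwitz class numbers
\be\label{hurwitz}
h_j(\tau)=3\sum_{n}H(4n-j)\,q^{n-j/4},\qquad q=e^{2\pi i\tau},\quad j=0,1,
\ee
whose modular completion is due to Zagier \cite{za}; see also \cite{bm}. Minahan, Nemeschansky, Vafa and Warner \cite{mnvw} proposed a quadratic anomaly equation for $SU(N)$. Mozgovoy \cite{moz} and Manschot \cite{ma1} computed the holomorphic series in all ranks on ruled surfaces and on $\bP^2$. Completions and anomaly equations in higher rank have been given by Manschot \cite{ma2}, Alexandrov, Manschot and Pioline \cite{amp}, Alexandrov \cite{al}, and Chattopadhyaya and Manschot \cite{cm}; see also \cite{ac}. For other groups, Kapranov \cite{kap} studied local series attached to a curve in $S$, and Bu \cite{bu} and Bu, Ib\'a\~nez N\'u\~nez and Kinjo \cite{bik} constructed invariants in the presence of strictly semistable objects. We know of no proof of the duality on a compact surface for a simple group that is not of type $A$.

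Our starting point is an idea of Wang and Zhou \cite{wz}. They regard a non-holomorphic completion as a Gaussian sum over graphs with a propagator $\kappa$. The derivative in $\kappa$ cuts one edge, so the anomaly equation can be proved for the graphs before any geometry is specified. They also observe that the equation then holds for whatever series one places at the vertices.

In this paper we apply that idea to $G$-bundles. The graphs are replaced by marked Dynkin diagrams, which index parabolic subgroups, and the propagator is the variance of a Gaussian perturbation of the stability condition. Let $S$ be a smooth projective rational surface over $\bC$ with Euler number $\chi_S$, and let $J$ be an ample class with $K\cdot J<0$. On $\bP^2$, on del Pezzo surfaces and on toric surfaces every ample class is allowed. Let $G$ be semisimple of rank $r$ with no factor of type $G_2$, $F_4$ or $E_8$. We construct an explicit completion $\wZ_G$ of $Z_G$ and prove (Theorem \ref{thm-dual} and Corollary \ref{cor-dual})
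\be\label{main}
\wZ_G(-1/\tau)=(-1)^r\vol(Y)^{-\chi_S}(\tau/i)^{r\chi_S/2}\,\wZ_{G^\vee}(\tau).
\ee
Here $Y$ is the cocharacter lattice of $G$, and instanton numbers on the two sides are measured by dual inner products. With the usual normalizations a special case is
\be\label{sp-so}
\wZ_{Sp(2r)}(-1/2\tau)=(-1)^r(\tau/i)^{r\chi_S/2}\,\wZ_{SO(2r+1)}(\tau),\qquad r\ge2.
\ee
As in \cite{kap}, we count bundles and do not compactify. For $SU(N)$, passing to torsion-free sheaves only multiplies the series by a power of $\eta(\tau)$.

A second ingredient is needed outside type $A$, where the moduli spaces of stable bundles are orbifolds. Ordinary Euler characteristics satisfy an anomaly equation whose coefficients distinguish a root system from its dual. For orbifold Euler characteristics the coefficient of a maximal parabolic $\sP$ becomes $\dim G/\sP$, which is the same for $G$ and $G^\vee$ (Theorem \ref{thm-hae}). It generalizes the coefficient $k(N-k)$ of \cite{mnvw}. The series $Z_G$ in \eqref{main} is therefore made of orbifold Euler characteristics, with a correction from strictly semistable bundles modelled on Joyce's \cite{jo}. Section \ref{sec-so5} shows the difference for $SO(5)$.

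We borrow several other ideas. The alternating sums over parabolic subgroups are those of Arthur \cite{ar} and Laumon--Rapoport \cite{lr}. Gaussian smoothing of signs goes back to Zwegers \cite{zw} and to \cite{abmp}, and the theta kernel of Section \ref{sec6} is of Kudla--Millson type \cite{km}. Crossing walls from a fibre class and blowing up is the method of Yoshioka \cite{yo} and G\"ottsche \cite{go}. Comparing two boundary points of the positive cone is a method of G\"ottsche--Zagier \cite{gz}. We claim no novelty for type $A$. We do not treat $G_2$, $F_4$ and $E_8$: these groups have no 't~Hooft flux, and our two boundary conditions then coincide.

Section \ref{sec2} contains the diagrammatics and the abstract recursion, and Section \ref{sec3} defines the partition functions. In Section \ref{sec4} we realize the diagrams by counting bundles over finite fields. The anomaly equation is proved in Section \ref{sec5}, and the duality in Section \ref{sec6}.

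\section{Diagrammatics of Root Systems and Abstract Gaussian Weights}\label{sec2}

In this section we attach a Gaussian integral to a marked Dynkin diagram and show that differentiation cuts the diagram.

\subsection{Marked Dynkin diagrams}

Let $R$ be a reduced root system spanning a Euclidean space $V$ of dimension $r$, with rational inner products. We fix no normalization of the lengths. Write $\Delta$ for the simple roots, $\{\varpi_\alpha\}$ for the dual basis, $\rho$ for the half sum of the positive roots and $W$ for the Weyl group. The coroots $\beta^\vee=2\beta/(\beta,\beta)$ form the dual system $R^\vee$ and span a lattice $Q$. The $\varpi_\alpha$ span a lattice $P\supset Q$. The corresponding lattices for $R^\vee$ are the dual lattices $P^*\subset Q^*$. We write $\vol$ for covolume.

We call $R$ \emph{admissible} if it has no component of type $G_2$, $F_4$ or $E_8$. This property passes to $R^\vee$ and to subsystems, and it implies $P\ne Q$ when $r>0$. From Section \ref{sec3} on, $R$ is admissible.

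A \emph{marked diagram} is a subset $I\subset\Delta$, and its \emph{edges} are the elements of $\Delta\setminus I$. Let $V_I$ be the span of $I$, let $V^I=V_I^\perp$, and write $x=x_I+x^I$. The root system $R_I=R\cap V_I$ has coroot lattice $Q_I=Q\cap V_I$. Its coweight lattice $P_I$ and its half sum $\rho_I$ are the projections of $P$ and $\rho$. To \emph{cut} the edge $\alpha$ is to regard $I$ as a marked diagram for $R_M$, where $M=\Delta\setminus\{\alpha\}$.

\begin{Example}
For $R=A_{N-1}$ a marked diagram is a decomposition $N=N_1+\dots+N_n$, that is, a chain with $n$ vertices and $n-1$ edges. Cutting an edge leaves two chains.
\end{Example}

\subsection{Gaussian weights and a recursion relation}

For $a\in V^I$ and $x\in V$ put
\[
\Gamma_I(a,x)=\prod_{\alpha\notin I}\bigl(\one_{(\alpha,a)>0}-\one_{(\varpi_\alpha,x)>0}\bigr).
\]
Since $(a,x)=\sum_{\alpha\notin I}(\alpha,a)(\varpi_\alpha,x)$, we have
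\be\label{sign}
\Gamma_I(a,x)\ne0\quad\Longrightarrow\quad(a,x)=-\sum_{\alpha\notin I}|(\alpha,a)|\,|(\varpi_\alpha,x)|.
\ee

\begin{Definition}
For $\kappa>0$ let $g_\kappa(X)=(2\pi\kappa)^{-r/2}e^{-(X,X)/2\kappa}$. The Gaussian weight of $I$ is the following entire function of $x\in V\otimes\bC$:
\[
\Gamma_I^\kappa(a,x)=\int_V\Gamma_I(a,X)\,g_\kappa(X-x)\,dX.
\]
\end{Definition}

Let $\Phi$ be the standard normal distribution function and let $n_\alpha=\varpi_\alpha/|\varpi_\alpha|$.

\begin{Theorem}\label{thm-cut}
Let $d$ be the differential in $(x,\kappa)$, and let $\Gamma^\kappa_{I,M}$ be the Gaussian weight of $I$ for $R_M$, where $M=\Delta\setminus\{\alpha\}$. Then
\[
d\Gamma_I^\kappa(a,x)=-\sum_{\alpha\notin I}d\Phi\Bigl(\frac{(n_\alpha,x)}{\sqrt\kappa}\Bigr)\,\Gamma^\kappa_{I,M}(a_M,x_M).
\]
\end{Theorem}

\begin{proof}
Both sides are pulled back along $(x,\kappa)\mapsto x/\sqrt\kappa$, so we may fix $\kappa=1$. The distributional differential of $\Gamma_I(a,X)$ has one term for each edge $\alpha$. This term is $-\delta((n_\alpha,X))\,d(n_\alpha,X)$ times the other factors. On the hyperplane $n_\alpha^\perp=V_M$ the other factors multiply to $\Gamma_{I,M}(a_M,X)$. Indeed, for $\beta\in M$ we have $(\beta,a)=(\beta,a_M)$, and $\varpi_\beta$ projects to the corresponding dual basis vector of $V_M$. Finally $g_1$ is the product of the Gaussians on $\bR n_\alpha$ and on $V_M$.
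\end{proof}

\section{Principal Bundles and Their Partition Functions}\label{sec3}

In this section we define two generating series, one for ordinary and one for orbifold Euler characteristics.

\subsection{Flux, instanton number and reductions}

Let $\Lambda=H^2(S,\bZ)$. It is unimodular of signature $(1,b-1)$, and $\chi_S=b+2$. We abbreviate $\Lambda\otimes Q$ to $\Lambda Q$, and so on. For $\lambda\in\Lambda V$, $H\in\Lambda_\bR$ and $n\in V$ we have contractions $\lambda\cdot H\in V$ and $(n,\lambda)\in\Lambda_\bR$. The pairing $(\lambda,\lambda')$ uses both forms. A \emph{polarization} is a positive multiple $J$ of an ample divisor with $J^2=1$ and $K\cdot J<0$.

Let $G_R$ be the adjoint group of $R$, with Lie algebra $\fg$, maximal torus $T$ and standard parabolics $\sP_I=\sL_I\sU_I$. A $G_R$-bundle $E$ has a \emph{flux} $w\in\Lambda P/\Lambda Q$, which we regard as a coset. Its \emph{instanton number} $k(E)$ is the quadratic characteristic number that equals $-(\lambda,\lambda)/2$ on the $T$-bundle of degree $\lambda\in\Lambda P$. If $R$ is irreducible with long roots of square $2$, then $k(E)=c_2(\ad E)/2h^\vee$.

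A \emph{reduction of type $I$} is a reduction of $E$ to $\sP_I$ over the generic point of $S$. It is regular outside finitely many points. A bundle with reductive structure group extends uniquely across such points \cite[Th.~6.13]{cs}, so the reduction determines an $\sL_I$-bundle $F$ on $S$. This has a degree $\lambda\in w/\Lambda Q_I$. We always write $\xi=\lambda^I\in\Lambda V^I$. The $G_{R_I}$-bundle induced by $F$ has flux $\lambda_I$ and instanton number $k(F)+(\xi,\xi)/2$.

For a nef class $H$, a bundle is \emph{$H$-semistable} if its adjoint bundle is slope semistable. A $J$-semistable bundle is \emph{stable} if it has no reduction with $I\ne\Delta$ and $\xi\cdot J=0$.

\subsection{Ordinary Euler characteristics}

Let $\cM_I(w,k)$ be the finite type stack of $J$-semistable bundles of flux $w$ and instanton number $k$, together with a reduction of type $I$ such that $\xi\cdot J=0$. Let $[\cM_I(w,k)]$ be its Hodge--Deligne series with both variables equal to $y$, where each component is multiplied by $y^{\chi(\ad E)}$.

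\begin{Definition}
We set
\be\label{defC}
C_R(w;y)=\sum_kq^k\sum_{I\subset\Delta}\Gamma^1_I(0,0)\,[\cM_I(w,k)],\qquad C_R(w)=C_R(w;1).
\ee
\end{Definition}

We prove in Theorem \ref{thm-reg} that the coefficients have no pole at $y=1$. The number $\Gamma^1_I(0,0)$ is $(-1)^{|\Delta\setminus I|}$ times a solid angle. Stable bundles occur only in the term $I=\Delta$, and contribute the Euler characteristic of their coarse moduli space. For $R=A_1$ the only other term has coefficient $-1/2$, as in Joyce's invariants \cite{jo}. Compare \cite{bik}, where such coefficients are given by a measure on cones.

\subsection{Orbifold Euler characteristics}

For $s\in T$ let $R_s=\{\beta:\beta(s)=1\}$. We call $s$ \emph{isolated} if $R_s$ spans $V$. There are finitely many isolated elements, and $R_s=R$ only for $s=1$. If $R'\subset R$ spans $V$ and $f$ is a function of the flux of $R'$, put $f^\uparrow(w)=\sum_{w'\subset w}f(w')$. The sum runs over the cosets of $\Lambda Q'$ in $w$.

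\begin{Definition}
Put $\cC_R=|W|\vol(P)\,C_R$. Define $\cZ_R=|W|\vol(P)\,Z_R$ recursively by
\be\label{defZ}
\cC_R=\sum_{s\ \mathrm{isolated}}\cZ_{R_s}^{\uparrow}.
\ee
For a group $G$ with root system $R$ and cocharacter lattice $Y$, where $Q\subset Y\subset P$, the partition function is
\be\label{defZG}
Z_G=\frac1{[P:Y]}\sum_{w\in\Lambda Y/\Lambda Q}Z_R(w).
\ee
\end{Definition}

In type $A$ only $s=1$ is isolated, so $Z_R=C_R$. The next lemma explains the definition and is not used later.

\begin{Lemma}
Solve \eqref{defZ} for $Z_R$ as a linear combination of the series $C_{R'}^\uparrow$. The bundles that induce stable $G_R$-bundles contribute to the coefficient of $q^k$ in $Z_R(w)$ exactly the orbifold Euler characteristic of the stack of stable bundles with invariants $(w,k)$.
\end{Lemma}

\begin{proof}
Let $G'\subset G_R$ be a connected subgroup containing $T$ with root system $R'$. Let $e(R')$ and $e^{\rm orb}(R')$ be the two Euler characteristics of the stack of $G'$-bundles that induce stable bundles with invariants $(w,k)$. These have finite automorphism groups, and $e(R')$ is their contribution to $C^\uparrow_{R'}(w)$.

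The number $e(R')$ is the orbifold Euler characteristic of the inertia stack. An automorphism amounts to a reduction to the centralizer of a conjugacy class $s$, and $s$ must be isolated for $R'$. Since $S$ is simply connected, the bundle reduces further to the identity component. The group of components has order $|\mathrm{Stab}_{W'}(s)|/|W(R'_s)|$. Hence
\[
|W'|\,e(R')=\sum_{s\in T}|W(R'_s)|\,e^{\rm orb}(R'_s),
\]
summed over the $s$ isolated for $R'$. The map from $T$ to the adjoint torus of $R'$ has degree $\vol(P)/\vol(P')$. So \eqref{defZ} for $R'$ is the same relation, with $C^\uparrow_{R'}$ in place of $e(R')$ and $\cZ^\uparrow_{R'}/(|W'|\vol(P))$ in place of $e^{\rm orb}(R')$.
\end{proof}

\section{Realization of the Diagrammatics by Counting Bundles}\label{sec4}

In this section we count bundles over finite fields. The result is a sum over marked diagrams that does not depend on the stability condition used at the vertices.

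\subsection{The Feynman rule}

Given functions $p_I$ on $\Lambda V^I$ and series $A_{R_I}$ depending on the flux, put
\be\label{rule}
\langle p,A\rangle(w)=\sum_{I\subset\Delta}\ \sum_{\lambda\in w/\Lambda Q_I}p_I(\xi)\,\frac{q^{-(\xi,\xi)/2}\,y^{2(\rho,\xi\cdot K)}}{(y-y^{-1})^{|\Delta\setminus I|}}\,A_{R_I}(\lambda_I).
\ee
For the empty root system all our series equal $1$.

Spread $S$ out over a finitely generated ring, and reduce to a finite field $\bF$ with $y^2$ elements, $y>1$. We take the characteristic large and all blown-up points rational. For an ample $H$ we use the following results.
\begin{enumerate}
\item[(F1)] Every bundle has a unique reduction with $F$ semistable and $(\alpha,\xi\cdot H)>0$ for all $\alpha\notin I$ \cite{bh}. It is called the canonical reduction.
\item[(F2)] If an $\sL_I$-bundle is semistable, so are the vector bundles associated with the weight spaces of the centre of $\sL_I$ in $\fg$ \cite{imp,bh}. Thus the canonical reduction induces the Harder--Narasimhan filtration of $\ad E$, and is determined by it.
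\item[(F3)] Semistable sheaves with fixed Chern classes form a bounded family \cite{la1}, and on a rational surface they satisfy Bogomolov's inequality \cite{la2}.
\end{enumerate}
The \emph{weight} of a bundle is $\wt(E)=y^{\chi(\ad E)}q^{k(E)}$. The \emph{mass} of a groupoid of bundles, possibly with extra structure, is $\sum\wt(E)/|\Aut|$.

\subsection{Counting reductions}

For a closed point $x$ of degree $d$ put
\[
\nu_{R,x}=\prod_{\beta>0}\prod_{n\ge1}\frac{1-(y^{-2}m_{\beta,n})^d}{1-m_{\beta,n}^d},\qquad
m_{\beta,n}=y^{-2(\rho,\beta^\vee)}q^{n(\beta^\vee,\beta^\vee)/2}.
\]
Let $\nu_R=\prod_{x\in S}\nu_{R,x}$. The zeta function of $S$ is $(1-m)^{-1}(1-y^2m)^{-b}(1-y^4m)^{-1}$. Hence the coefficients of $\nu_R$ are Laurent polynomials in $y$, and $\nu_R=1$ at $y=1$.

\begin{Lemma}\label{lem-count}
Let $F$ be an $\sL_I$-bundle with $H^2(S,F(\fu_I))=0$, and let $D$ be a set of closed points. Consider bundles $E$ with a reduction of type $I$ that is regular outside $D$, and with an isomorphism of its Levi bundle with $F$. Their mass is
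\[
\wt(F)\,y^{2(\rho,\xi\cdot K)}\prod_{x\in D}\nu_{R,x}/\nu_{R_I,x}.
\]
\end{Lemma}

\begin{proof}
We may assume that $D$ is finite and that $R$ is irreducible with long roots of square $2$. The objects to be counted are the torsors on $S\setminus D$ under the group $F(\sU_I)$.

\emph{Step 1.} Trivialize $F$ near $x\in D$ and write the completed local ring as $\cO[[\zeta]]$, where $\cO=\bF_x[[\pi]]$ has fraction field $\cK$. Let $\cU(\cK)$ be the kernel of $\sU_I(\cK[\zeta^{-1}])\to\sU_I(\cK)$, and define $\cU(\cO)$ likewise. An element $u$ of $N_x=\cU(\cO)\backslash\cU(\cK)$ glues the charts $\zeta\ne0$ and $\pi\ne0$ to a torsor on the punctured neighbourhood $X_x^\circ$. Let $\Psi\ge0$ be a function of the isomorphism classes of the restrictions to the $X_x^\circ$. We claim that
\be\label{torsors}
\sum_{\text{torsors on }S\setminus D}\frac{\Psi}{|\Aut|}=y^{-2\chi(F(\fu_I))}\sum_{u\in\prod N_x}\Psi(u).
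\ee
Use induction along the central filtration of $F(\sU_I)$, whose quotients are vector bundles $\cV$ with $H^2(S,\cV)=0$. For these we have $H^2(S\setminus D,\cV)=0$, $H^0(S\setminus D,\cV)=H^0(S,\cV)$, and an exact sequence
\[
0\to H^1(S,\cV)\to H^1(S\setminus D,\cV)\to\bigoplus_xH^1(X_x^\circ,\cV)\to0.
\]
Let $\cV$ be the central term. Every torsor under the quotient group lifts, and its lifts are a principal homogeneous space for the groupoid of $\cV$-torsors. The sum of $\Psi/|\Aut|$ over the lifts is therefore $y^{-2\chi(\cV)}$ times the sum of $\Psi$ over the translates of one lift by $\bigoplus H^1(X_x^\circ,\cV)$. The fibres of $N_x$ over the corresponding set for the quotient group are principal homogeneous spaces for $\zeta^{-1}(\cK/\cO)[\zeta^{-1}]\otimes\cV_x=H^1(X_x^\circ,\cV)$. This gives the inductive step.

\emph{Step 2.} The reduction filters $\ad E$. The graded sheaf has finite colength in $F(\fg)$, and the colength $l(u)$ at $x$ depends only on $u\in N_x$. Riemann--Roch gives $\chi(F(\fu_I)^*)-\chi(F(\fu_I))=2(\rho,\xi\cdot K)$. By \eqref{torsors} the mass is
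\[
\wt(F)\,y^{2(\rho,\xi\cdot K)}\prod_xc_{I,x},\qquad c_{I,x}=\sum_{u\in N_x}\mathsf t^{\,d\,l(u)},\quad\mathsf t=y^{-1}q^{1/2h^\vee}.
\]
Now take $D=\{x\}$, $I=\emptyset$ and the trivial $T$-bundle. Count the same objects in two stages, first for the Borel subgroup of $\sL_{I'}$ and then for $\sP_{I'}$. In the second stage the $H^2$ vanishes, because the bundle in question is filtered by ideal sheaves of finite colength. We get $c_{\emptyset,x}(R)=c_{I',x}(R)\,c_{\emptyset,x}(R_{I'})$. It remains to prove $c_{\emptyset,x}=\nu_{R,x}$, and we may take $d=1$.

\emph{Step 3.} Let $v_0$ be the vacuum vector, corresponding to $\fg[\zeta]$, in the semi-infinite wedge of $\fg[\zeta^{\pm1}]$. It is a highest weight vector of level $2h^\vee$ for the affine Kac--Moody group. The sections of $\ad E$ form the module
\[
\mathsf M=\fg(\cO((\zeta)))\cap u\,\fg(\cO[[\zeta]][\pi^{-1}]),
\]
which is saturated over $\cO$. Its wedge is thus a primitive vector on the line $\cK uv_0$. The coefficient of $v_0$ in this wedge is the determinant of the projection $\mathsf M\to\fg(\cO[[\zeta]])$, computed modulo a high power of $\zeta$. The projection is triangular for the filtration of Step 2, so the determinant has valuation $l(u)$. The coefficient of $v_0$ in $uv_0$ is $1$. Hence $l(u)$ is the order of the pole of $uv_0$ in $\pi$.

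For a dominant $\mu\in Q$, the affine roots $a=n\delta-\beta$ with $\beta>0$ and $1\le n\le(\beta,\mu)$ form the inversion set of a translation. The root groups of their negatives generate a finite-dimensional subgroup $\cU_\mu$, and these subgroups exhaust $\cU$. We apply the Gindikin--Karpelevich formula for a single element of the affine Weyl group, which follows by reduction to $SL_2$ \cite{ga,ll}. It states that
\[
\sum_{u\in\cU_\mu(\cO)\backslash\cU_\mu(\cK)}\mathsf t^{\,l(u)}=\prod_a\frac{1-y^{-2}x_a}{1-x_a},\qquad x_a=y^{2\,\mathrm{ht}(a^\vee)}\,\mathsf t^{\langle\mathrm{weight}(v_0),a^\vee\rangle}.
\]
With $n'=n(\beta^\vee,\beta^\vee)/2$, the height is $n'h^\vee-(\rho,\beta^\vee)$ and the exponent of $\mathsf t$ is $2h^\vee n'$. So $x_a=m_{\beta,n}$, and we let $\mu\to\infty$.
\end{proof}

Let $A^H_R(w)$ be $\nu_R^{-1}$ times the mass of the $H$-semistable bundles of flux $w$. The centre of $\sL_I$ is a split torus and $\mathrm{Br}(S_\bF)=0$. Hence a $G_{R_I}$-bundle of flux $\lambda_I$ has exactly one lift of degree $\lambda$, and the automorphisms of the lift form the $\bF$-points of this torus. Suppose that the $H^2$ in Lemma \ref{lem-count} vanishes for all $H$-semistable $F$ of degree $\lambda$. Then the reductions with such a Levi bundle have mass
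\be\label{stratum}
\nu_R\cdot\frac{q^{-(\xi,\xi)/2}\,y^{2(\rho,\xi\cdot K)}}{(y-y^{-1})^{|\Delta\setminus I|}}\,A^H_{R_I}(\lambda_I).
\ee
This is the origin of the rule \eqref{rule}. By (F2) and Serre duality the vanishing holds if $H$ is ample, $K\cdot H<0$ and all $(\alpha,\xi\cdot H)\ge0$.

\subsection{Blow-ups and rulings}

For $a\in P/Q$ put $\theta_a(q,y)=\sum_{\mu\in a}q^{(\mu,\mu)/2}y^{-2(\rho,\mu)}$.

\begin{Lemma}\label{lem-blow}
Let $\widehat S$ be the blow-up of $S$ at a point $x$, with exceptional curve $e$. For a nef class $H$ on $S$ we have $A^H_{R,\widehat S}(w+ae)=\theta_a\,A^H_{R,S}(w)$. If the $p_I$ depend only on the image of $\xi$ in $\Lambda V^I$, the same relation holds for $\langle p,A^H\rangle$.
\end{Lemma}

\begin{proof}
A bundle on $\widehat S$ consists of a bundle on $S$ and a modification along $e$, and one is $H$-semistable if and only if the other is. The bundle on $S$ is trivial on the formal neighbourhood of $x$. So the modifications multiply the mass by a universal series $B_a$.

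Count the bundles on $\widehat S$ with a Borel reduction that is regular outside $e$ and whose $T$-bundle is trivialized outside $e$. The degree of that $T$-bundle is $\mu e$ with $\mu\in a$. Lemma \ref{lem-count} on $S$ gives $y^r\nu_{R,x}B_a$, and on $\widehat S$ it gives $y^r\theta_a\prod_{x'\in e}\nu_{R,x'}$. This proves the first claim. The second follows on splitting $\mu=\mu_I+\mu^I$ in $\theta_a$.
\end{proof}

\begin{Lemma}\label{lem-theta}
At $y=1$ the $\theta_a$ have no common zero in the upper half plane.
\end{Lemma}

\begin{proof}
We may assume $R$ irreducible. In types $B$, $C$ and $D$ a rescaled $\bZ^r$ lies between $Q$ and $P$, and its theta function does not vanish. In the other types $Q$ is a proper primitive sublattice of $L=\bZ^{r+1}$ or $L=E_8$. For $x\perp Q$ the series $\sum_{\mu\in L}q^{(\mu,\mu)/2}e^{2\pi i(\mu,x)}$ is a linear combination of the $\theta_a$. For $\bZ^{r+1}$ it is nonzero at $x=0$. For $E_8$ it begins with $E_4+c\,(x,x)E_4'$, where $c\neq0$, and the zeros of $E_4$ are simple.
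\end{proof}

Let $\Sigma_n$ be a Hirzebruch surface with fibre class $f$. Put $\delta_f(w)=1$ if $w\cdot f=0$ in $P/Q$, and $\delta_f(w)=0$ otherwise.

\begin{Lemma}\label{lem-fibre}
On $\Sigma_n$ we have $A^f_R(w)=\delta_f(w)B_R$, where $B_R$ depends on neither $w$ nor $n$.
\end{Lemma}

\begin{proof}
A bundle is $f$-semistable exactly when it is trivial on the geometric generic fibre. This forces $w\cdot f=0$. Choose a section $C$. Outside finitely many fibres the bundle is canonically the pull-back of its restriction to $C$. So it consists of a bundle on $C$, whose degree determines $w$, and of modifications along fibres that are trivial along $C$. The modifications contribute a universal Euler product.

It remains to see that the components of the stack of $G_R$-bundles on $\bP^1$ have equal numbers of points. Add a Borel reduction at one point. The components are then permuted transitively by the normalizer of the Iwahori subgroup.
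\end{proof}

\subsection{Independence of the stability condition}

A rational surface $S\ne\bP^2$ has a birational morphism to some $\Sigma_n$. Fix one, with fibre class $f$, so that $f^2=0$ and $K\cdot f=-2$. Let $\mathbb H_S$ be the sheet of $\{J^2=1\}\subset\Lambda_\bR$ that meets the ample cone. For $J\in\mathbb H_S$ and $\xi\in\Lambda V^I$ put
\[
\epsilon=f\cdot J>0,\qquad a=\xi\cdot f/\epsilon,\qquad c=\xi\cdot J.
\]
Let $\xi_0$ be the component of $\xi$ orthogonal to $f$ and $J$, and let $|\xi_0|^2=-(\xi_0,\xi_0)$. Then
\be\label{coords}
-(\xi,\xi)=|a|^2-2(a,c)+|\xi_0|^2,\qquad \xi\cdot K=(K\cdot J)a-\frac2\epsilon(c-a)+\xi_0\cdot K.
\ee
For $X\in V$ and a nef class $H$ define
\[
T^H(X)=\bigl\langle\Gamma(\xi\cdot H,\ \xi\cdot J+X),\,A^H\bigr\rangle.
\]
The sum $T^f(X)$ is a finite combination of the $A^f_{R_I}$ with series
\[
\vartheta(X)=\sum_{\xi}\Gamma_I(a,c+X)\,q^{-(\xi,\xi)/2}y^{2(\rho,\xi\cdot K)},
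\]
where $\xi$ runs over a rational coset of $\Lambda(Q\cap V^I)$. Write $q=e^{2\pi i\tau}$, $v=\im\tau$ and $y=e^{2\pi iz}$.

\begin{Lemma}\label{lem-est}
For $|y|>1$ each coefficient of $\vartheta(X)$ converges absolutely to a rational function of $y$. There is $c_0>0$ such that the resulting $q$-series converges for $0<|z|<c_0\min(1,v)$. The function $z^r\vartheta(X)$ is holomorphic also at $z=0$, and
\be\label{growth}
|z^r\vartheta(X)|\le C\exp(\pi v|X|^2+C|X|)
\ee
locally uniformly in $(\tau,z,J)$. If also $\im z<0$, such a bound holds for the sum of the absolute values of the terms, even after multiplying them by a polynomial in $\xi$.
\end{Lemma}

\begin{proof}
Put $x=c+X^I$. By \eqref{sign} and \eqref{coords}, a nonzero term has
\be\label{expo}
-(\xi,\xi)=|a+X|^2-|X|^2+|\xi_0|^2+2\sum_{\alpha\notin I}|(\alpha,a)|\,|(\varpi_\alpha,x)|.
\ee
Group the terms according to the set $E_0$ of edges with $(\alpha,a)=0$. For $\alpha\in E_0$ we have $(\varpi_\alpha,x)>0$. Choose $N>0$ with $N\alpha^I\in Q$ for all edges $\alpha$. For $\alpha\in E_0$, translation of $\xi$ by $N\alpha^If$ fixes $a$ and $(\xi,\xi)$. It raises $(\varpi_\alpha,x)$ by $N\epsilon$ and fixes the other coordinates of $x$. It multiplies the term by $y^{-4N(\rho,\alpha^I)}$, and $(\rho,\alpha^I)=(\rho-\rho_I,\alpha)>0$.

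Summing these geometric series gives $\prod_{\alpha\in E_0}(1-y^{-4N(\rho,\alpha^I)})^{-1}$ times the sum of the \emph{reduced} terms, those with $(\varpi_\alpha,x)\le N\epsilon$ for all $\alpha\in E_0$. For the other edges $|(\alpha,a)|$ is at least a fixed multiple of $1/\epsilon$. So \eqref{expo} leaves finitely many reduced terms for each power of $q$. If $c_0$ is small, \eqref{coords} and \eqref{expo} bound a reduced term by
\be\label{reduced}
C\exp\Bigl(-\pi v\bigl(|a+X|^2-|X|^2+|\xi_0|^2\bigr)-c_1v|x|/\epsilon+C_J|z|\bigl(|a|+|X|+|\xi_0|\bigr)\Bigr).
\ee
Here $c_1>0$ and $C$ do not depend on $J$, and $C_J$ is locally bounded. Since $(a,x,\xi_0)$ determines $\xi$, all the claims follow by summation.
\end{proof}

\begin{Theorem}\label{thm-indep}
Let $J$ be a polarization, or let $S=\Sigma_1$ and let $J$ be the pull-back of a line. Then $T^J(X)=T^f(X)$ for every $X\in V$. In particular $A^J=T^f(0)$.
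\end{Theorem}

\begin{proof}
We work modulo a fixed power of $q$. Put $H_t=f/\epsilon+tJ$ for rational $t\ge0$, and $H_\infty=J$. For $0<t<\infty$ this is a multiple of an ample divisor, and $K\cdot H_t<0$.

\emph{Walls.} Suppose that the semistability of a vector bundle changes at some $t\in(0,\infty)$. By (F3) there is an integral class $\eta$ with $\eta\cdot H_t=0$, $\eta\cdot f\ne0$ and $\eta^2\ge-C$, where $C$ depends only on the rank and the Chern classes \cite[\S4.C]{hl}. The first formula in \eqref{coords} leaves finitely many such $\eta$. So $A^{H_t}$ is constant between finitely many rational values of $t$. Write $t_0\pm$ for values close to $t_0\in[0,\infty]$ on one side.

For a fixed $E$, the Harder--Narasimhan filtration of $\ad E$ at $t_0\pm$ is the one for the lexicographic pair of slopes $(\mu_{H_{t_0}},\mu_{H_{t_1}})$, with $t_1$ on that side. This holds because slopes of subsheaves are discrete and bounded above. By (F2) the canonical reduction is constant at $t_0\pm$, and $E$ is $H_{t_0}$-semistable if and only if this reduction has $\xi\cdot H_{t_0}=0$. Now \eqref{stratum} gives
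\be\label{wall}
A^{H_{t_0}}=\Bigl\langle\prod_{\alpha\notin I}\one_{(\alpha,\xi\cdot H_{t_0})=0}\,\one_{(\alpha,\xi\cdot H_{t_0\pm})>0},\ A^{H_{t_0\pm}}\Bigr\rangle.
\ee
For $t_0>0$ the sum is finite by the Hodge index theorem. For $t_0=0$ it converges absolutely by \eqref{coords}, since $a=0$, $\xi_0$ is bounded and $c$ is dominant. In all cases only nonnegative powers of $q$ occur.

\emph{Crossing a wall.} Insert \eqref{wall}, for each $R_I$, into $T^{H_{t_0}}(X)$. We obtain a sum over $I'\subset I$ and $\xi'\in\Lambda V^{I'}$, where $\xi'-\xi$ lies in $\Lambda V_I$ and is orthogonal to $H_{t_0}$. An edge $\alpha$ of $I'$ carries the factor
\[
\one_{(\alpha,\xi'\cdot H_{t_0})=0}\,\one_{(\alpha,\xi'\cdot H_{t_0\pm})>0}\qquad\text{or}\qquad
\one_{(\alpha,\xi'\cdot H_{t_0})>0}-\one_{(\varpi_\alpha,\xi'\cdot J+X)>0},
\]
according as $\alpha\in I$ or $\alpha\notin I$. Summing over $I$ adds these two factors. Their sum is the factor of $\alpha$ in $\Gamma_{I'}(\xi'\cdot H_{t_0\pm},\xi'\cdot J+X)$. Hence $T^{H_{t_0}}(X)$ equals the sum $T^{t_0\pm}(X)$ of the termwise limits. For $t_0=0$ all these sums converge absolutely by Lemma \ref{lem-est}.

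\emph{Passing to the limit.} A nonzero term of $T^{H_t}(X)$ has $(a+tc,c+X)\le0$ by \eqref{sign}. Either $|c|\le2|X|$, or else $t<\infty$ and
\[
-(\xi,\xi)\ge|a|^2+2(a,X)+t|c|^2+|\xi_0|^2.
\]
Thus for $t\ge t_1>0$ only finitely many $\xi$ occur, and $T^{H_t}(X)$ is constant on $(0,\infty]$. Also $t|c|\to0$ uniformly over the nonzero terms as $t\to0$, while $(\alpha,a)$ lies in a discrete set. So for small $t$ each term of $T^{H_t}(X)$ is a term of $T^{0+}(X)$. Each term of the latter occurs for all small $t$. Absolute convergence now gives $T^{H_t}(X)=T^{0+}(X)=T^f(X)$.

Finally, if $\Gamma_I(c,c)\ne0$ then $c=0$ by \eqref{sign}, and so $I=\Delta$. Hence $T^J(0)=A^J$.
\end{proof}

Call a $q$-series with coefficients in $\bQ(y)$ \emph{convergent} if, after multiplication by a fixed power of $z$, it converges to a holomorphic function on a region $\{v>v_0,\ |z|<r_0\}$ for every $v_0>0$, with $r_0$ depending on $v_0$.

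\begin{Corollary}\label{cor-conv}
The series $A^f_R$ and $A^J_R$ are values of convergent series that do not depend on $\bF$. This includes $A^J_R$ on $\bP^2$. Over $\bC$ we have
\be\label{holpart}
C_R(w;y)=\nu_R\,\bigl\langle\one_{\xi\cdot J=0}\,\Gamma^1(0,0),\,A^J\bigr\rangle(w).
\ee
\end{Corollary}

\begin{proof}
We use induction on $r$. On $\Sigma_0=\bP^1\times\bP^1$ there are two rulings $f$ and $g$, and $T^f(0)=A^J=T^g(0)$. By Lemma \ref{lem-fibre}, this expresses $(\delta_f-\delta_g)B_R$ through the $B_{R_I}$ with $I\ne\Delta$ and series $\vartheta(0)$. Since $P\ne Q$, we have $\delta_f\ne\delta_g$. So the claim holds for $B_R$ by Lemma \ref{lem-est}. It follows for $A^f$ by Lemma \ref{lem-blow}, and for $A^J$ by Theorem \ref{thm-indep}. On $\bP^2$ we divide the series of $\Sigma_1$ by $\theta_a$. The quotient is convergent by Lemma \ref{lem-theta}, because $\theta_0\to1$ as $v\to\infty$.

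For a reduction with $\xi\cdot J=0$, the bundle $E$ is semistable if and only if $F$ is, by (F2). So \eqref{stratum} proves \eqref{holpart} with masses in place of Hodge--Deligne series. It suffices to treat irreducible $R$. Then the number of points of each $\cM_I(w,k)$ is a fixed rational function of $y$. The function is even, since its values for prime fields are rational. Stratify $\cM_I(w,k)$ by quotients of varieties by general linear groups and apply Katz's theorem \cite{katz}, by which a polynomial point count equals the Hodge--Deligne polynomial.
\end{proof}

\section{The Holomorphic Anomaly Equation}\label{sec5}

In this section we average $T^J(X)$ over $X$. Theorem \ref{thm-cut} then becomes a differential equation, and we find its boundary conditions.

\subsection{The completed series}

\begin{Definition}
For a polarization $J$ and $0<\kappa<1/2\pi v$, put $\mathsf m=4\pi iz\kappa(K\cdot J)\rho$ and
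\be\label{defF}
\wF_R=\int_VT^J(X)\,g_\kappa(X-\mathsf m)\,dX=\bigl\langle\Gamma^\kappa(\xi\cdot J,\ \xi\cdot J+\mathsf m),\,A^J\bigr\rangle.
\ee
\end{Definition}

A nonzero term of $T^J(X)$ has $|\xi\cdot J|\le|X|$ by \eqref{sign}. So the sum of the absolute values obeys a bound of the form \eqref{growth}, and \eqref{defF} converges for small $z\ne0$. For small $X$ only terms with $\xi\cdot J=0$ occur. Hence, uniformly on a small circle around $z=0$,
\be\label{limit}
\lim_{\kappa\to0}\wF_R=\bigl\langle\one_{\xi\cdot J=0}\,\Gamma^1(0,0),\,A^J\bigr\rangle.
\ee

For $S\ne\bP^2$ we may replace $T^J$ by $T^f$ in \eqref{defF}. By Lemma \ref{lem-est} this extends $\wF_R$ to all $J\in\mathbb H_S$, as a meromorphic function of $z$ near $0$. For $\bP^2$ the set $\mathbb H_S$ is a point. Consider a blow-up that respects the ruling, or the blow-up $\Sigma_1\to\bP^2$. Lemma \ref{lem-blow} gives
\be\label{blowF}
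\wF_{R,\widehat S}(w+ae)=\theta_a\,\wF_{R,S}(w)\qquad(J\in\mathbb H_S).
\ee
Since $\Sigma_n$ and $\Sigma_{n+1}$ have a common blow-up with the same ruling, every rational surface is joined to $\Sigma_0$ by a chain of such blow-ups and blow-downs.

\subsection{Realization of the recursion relation}

A line $\ell\subset V$ is an \emph{axis} if $R_\ell=R\cap\ell^\perp$ spans $\ell^\perp$. Let $n$ be a unit vector on $\ell$, and let $\lambda_\ell$ be the projection of $\lambda$ to $\Lambda\ell^\perp$. For an even function $\phi$ on $\Lambda_\bR$ and a function $F$ of the flux of $R_\ell$, put
\[
\Theta_\ell[\phi,F](w)=\sum_{\lambda\in w/\Lambda Q_\ell}\phi\bigl((n,\lambda)\bigr)\,F(\lambda_\ell).
\]
Let $d$ be the differential in $(J,\kappa)$ at fixed $(\tau,z)$. For $\sigma\in\Lambda_\bR$ define one-forms
\[
D(\sigma,\varepsilon)=q^{-\sigma^2/2}e^{\varepsilon\,\sigma\cdot K}\,d\Phi\Bigl(\frac{\sigma\cdot J+\varepsilon\kappa\,K\cdot J}{\sqrt\kappa}\Bigr),\qquad
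\omega(\sigma)=-\partial_\varepsilon D(\sigma,0).
\]
Note that $D(-\sigma,\varepsilon)=-D(\sigma,-\varepsilon)$. Put $m_\ell=\sum_{\beta>0}|(\beta,n)|$.

\begin{Lemma}\label{lem-rec}
With $\varepsilon=2\pi iz\,m_\ell$ in the term of $\ell$,
\be\label{rec}
|W|\,d\wF_R=-\sum_{\ell}|W(R_\ell)|\;\Theta_\ell\Bigl[\frac{D(\cdot,\varepsilon)-D(\cdot,-\varepsilon)}{y-y^{-1}},\ \wF_{R_\ell}\Bigr].
\ee
\end{Lemma}

\begin{proof}
For $S\ne\bP^2$ and $\im z<0$ we have $\wF_R=\langle\Gamma^\kappa(\xi\cdot f,\xi\cdot J+\mathsf m),A^f\rangle$. Only the second argument and $\kappa$ vary. By Lemma \ref{lem-est} we may differentiate termwise and rearrange. For $\bP^2$ we use \eqref{defF}.

Apply Theorem \ref{thm-cut}, and collect the terms with a given cut edge $\alpha$ and a given class $\lambda\in w/\Lambda Q_M$. Put $\sigma=(n_\alpha,\lambda)$. The factors of \eqref{rule} split along $V=\bR n_\alpha\oplus V_M$, and $\rho$ projects to the half sum for $R_M$. Since $2(\rho,n_\alpha)=m_\ell$ for $\ell=\bR n_\alpha$, we get
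\[
d\wF_R(w)=-\frac1{y-y^{-1}}\sum_{\alpha\in\Delta}\sum_{\lambda\in w/\Lambda Q_M}D(\sigma,\varepsilon)\,\wF_{R_M}(\lambda_M).
\]
Each unit vector on an axis is $W$-conjugate to exactly one $n_\alpha$, whose stabilizer is $W(R_M)$, and $W$ preserves the coset $w$. So we may sum over all such unit vectors instead. Combining $n$ with $-n$ gives \eqref{rec}.

The functions $\wF$ are holomorphic for small $z\ne0$ and locally bounded in $(J,\kappa)$. By Vitali's theorem they are continuous in $(J,\kappa)$. The integrated form of \eqref{rec} therefore extends from $\im z<0$ to all small $z\ne0$.
\end{proof}

\subsection{Boundary conditions}

On $\Sigma_0$ the polarizations are dense in $\mathbb H_S$, so the two rulings define the same $\wF_R$. We say that a function of $(w,J)$ on $\Sigma_0$ \emph{satisfies the boundary conditions} if, for each ruling $f$, its distance from the line $\bC\delta_f$ tends to $0$ as $f\cdot J\to0$. The two lines are distinct when $r>0$. So such a function vanishes if it is independent of $J$.

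\begin{Lemma}\label{lem-bdy}
Fix $\tau$ and let $\kappa=1/4\pi v$. Every Laurent coefficient of $\wF_R$ at $z=0$ satisfies the boundary conditions.
\end{Lemma}

\begin{proof}
We prove this for $\wF_R$, uniformly on a sufficiently small circle $|z|=r_0$. Let $\epsilon\to0$. We have $\xi_0=0$, and both $K\cdot J$ and the constant $C_J$ in \eqref{reduced} are $O(1/\epsilon)$. Also
\[
|g_\kappa(X-\mathsf m)|\le C\exp\bigl(-2\pi v|X|^2+Cr_0|X|/\epsilon+Cr_0^2/\epsilon^2\bigr).
\]
Consider first the terms of $T^f$ with $a\ne0$. Then $\epsilon a$ is a nonzero vector of a fixed lattice. For fixed $a$, the vector $x/\epsilon$ runs over a translate of a fixed lattice. Combine \eqref{reduced} with $|a+X|^2+|X|^2\ge\frac13(|a|^2+|X|^2)$. For small $r_0$ these terms contribute $O(e^{-c_2/\epsilon^2})$ with $c_2>0$.

A nonzero term with $a=0$ has $\xi\cdot f=0$ and $\lambda_I\cdot f\in Q_I$, by Lemma \ref{lem-fibre}. Hence $\delta_f(w)=1$ and $\lambda=\mu f$, where $\mu$ runs over a coset $\mu_0+Q$ modulo $Q_I$. Let $Q^I$ be the projection of $Q$ to $V^I$. These terms add up to $(y-y^{-1})^{-|\Delta\setminus I|}B_{R_I}$ times
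\[
y^{4(\rho^I,X)/\epsilon}\,\psi(\mu_0^I+X^I/\epsilon),\qquad\psi(x)=\sum_{\mu\in Q^I}\Gamma_I(0,\mu+x)\,y^{-4(\rho,\mu+x)}.
\]
After its geometric series are summed, $\psi$ is a bounded $Q^I$-periodic function, independent of $\epsilon$ and $w$. Expand it in a Fourier series and integrate against $g_\kappa(X-\mathsf m)$. The mode $m$ contributes at most
\[
C\exp\bigl(\epsilon^{-2}(-2\pi^2\kappa|m|^2+Cr_0(|m|+1))\bigr).
\]
For small $r_0$ the sum over $m\ne0$ tends to $0$. The mode $m=0$ does not depend on $\mu_0$, so it contributes a multiple of $\delta_f$.
\end{proof}

\subsection{The anomaly equation for Euler characteristics}

\begin{Theorem}\label{thm-reg}
The function $\wF_R$ is regular at $z=0$. The coefficients of $C_R(w;y)$ are regular at $y=1$, and $C_R(w)$ converges on the upper half plane. The function $\widehat C_R=\wF_R|_{z=0}$ tends to $C_R$ as $\kappa\to0$.
\end{Theorem}

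\begin{proof}
We use induction on $r$. The first argument of $\Theta_\ell$ in \eqref{rec} is regular at $z=0$, and so is the second by induction. Thus the polar coefficients of $\wF_R$ do not depend on $(J,\kappa)$. On $\Sigma_0$ they vanish by Lemma \ref{lem-bdy}. By \eqref{blowF} and Lemma \ref{lem-theta}, regularity on $S$ is equivalent to regularity on $\widehat S$. So it holds on every rational surface. The other statements follow from \eqref{limit} and \eqref{holpart}, because $\nu_R=1$ at $y=1$.
\end{proof}

Define $\wcC_R$, $\wcZ_R$, $\wZ_R$ and $\wZ_G$ from $\widehat C_R$ by \eqref{defZ} and \eqref{defZG}. They tend to the holomorphic series as $\kappa\to0$.

\begin{Theorem}\label{thm-hae}
We have
\be\label{hae}
d\wcZ_R=\sum_{\ell}|R^+\setminus R_\ell|\;\Theta_\ell\bigl[\omega,\wcZ_{R_\ell}\bigr].
\ee
\end{Theorem}

\begin{proof}
Let $p_\ell$ generate $P\cap\ell$. Its length is $\vol(P)/\vol(P_\ell)$. At $z=0$, equation \eqref{rec} becomes
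\be\label{haeC}
d\wcC_R=\sum_\ell\Bigl(\sum_{\beta>0}|(\beta,p_\ell)|\Bigr)\Theta_\ell\bigl[\omega,\wcC_{R_\ell}\bigr].
\ee
By \eqref{defZ} and induction on $|R|$, it suffices to check that the right-hand sides of \eqref{hae} for all $R_s$ add up to that of \eqref{haeC}. Their sum runs over triples $(s,\ell,\beta)$, where $R_s\cap R_\ell$ spans $\ell^\perp$, $\beta\in R^+\setminus R_\ell$ and $\beta(s)=1$. The summand is
\[
\sum_{\lambda\in w/\Lambda Q(R_s\cap R_\ell)}\omega\bigl((n,\lambda)\bigr)\,\wcZ_{R_s\cap R_\ell}(\lambda_\ell).
\]
It depends on $s$ only through its image $\bar s$ in $T/p_\ell(\bC^*)$. This quotient is the adjoint torus of $R_\ell$, and the spanning condition says that $\bar s$ is isolated. For given $\bar s$, $\ell$ and $\beta$, the equation $\beta(s)=1$ has exactly $|(\beta,p_\ell)|$ solutions. Summing over $\bar s$ and using \eqref{defZ} for $R_\ell$ gives \eqref{haeC}.
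\end{proof}

From now on we take the propagator to be $\kappa=1/4\pi v$. Write $\sigma_\perp$ and $K_\perp$ for the components orthogonal to $J$, and put
\[
\mathsf G_\tau(\sigma)=\exp\bigl(-\pi i\bar\tau(\sigma\cdot J)^2-\pi i\tau\sigma_\perp^2\bigr).
\]
Direct differentiation gives
\[
\omega=\frac{q^{-\sigma^2/2}}{\sqrt\kappa}\,\Phi'\Bigl(\frac{\sigma\cdot J}{\sqrt\kappa}\Bigr)
\Bigl\{\bigl((\sigma\cdot J)(\sigma\cdot K_\perp)-\kappa K\cdot J\bigr)\frac{d\kappa}{2\kappa}-(\sigma\cdot K_\perp)(\sigma\cdot dJ)-\kappa K_\perp\cdot dJ\Bigr\},
\]
and the factor before the braces equals $\sqrt{2v}\,\mathsf G_\tau(\sigma)$. Since $\partial_{\bar\tau}\kappa=-2\pi i\kappa^2$, the $\kappa$-component of \eqref{hae} reads as follows.

\begin{Corollary}[Holomorphic anomaly equation]
With $M=\Delta\setminus\{\alpha\}$ and $\sigma=(n_\alpha,\lambda)$,
\begin{multline*}
\frac{\partial\wZ_R(w)}{\partial\bar\tau}=\frac{i}{4\sqrt{2v}}\sum_{\alpha\in\Delta}\frac{\dim G_R/\sP_M}{|\varpi_\alpha|}\\
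\times\sum_{\lambda\in w/\Lambda Q_M}\Bigl(\frac{K\cdot J}{4\pi v}-(\sigma\cdot J)(\sigma\cdot K_\perp)\Bigr)\mathsf G_\tau(\sigma)\,\wZ_{R_M}(\lambda_M).
\end{multline*}
\end{Corollary}

Here $\wZ_{R_M}$ is the product of the series of the components of the cut Dynkin diagram. So the equation is at most quadratic, except at a branch node, where it is cubic.

\begin{Example}
For $A_1$ on $\bP^2$ the right-hand side is $\frac{3}{16\pi i}v^{-3/2}\sum_{n\in\bZ+w/2}\bar q^{\,n^2}$. This is the anomaly of the completion of \eqref{hurwitz} \cite{za,vw}.
\end{Example}

\section{Application to S-Duality}\label{sec6}

In this section we deduce the duality from the $J$-component of \eqref{hae}, and then give examples.

\subsection{The duality theorem}

For a function $F$ of the flux of $R^\vee$, define a function of the flux of $R$ by
\[
(\sS F)(w)=\vol(Q)^{-b}\sum_{w'\in\Lambda Q^*/\Lambda P^*}e^{2\pi i(w,w')}F(w').
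\]

\begin{Theorem}\label{thm-dual}
For every admissible root system $R$, every rational surface $S$ and every polarization $J$,
\[
\wcZ_R(-1/\tau)=(-1)^r(\tau/i)^{r\chi_S/2}\,\sS\wcZ_{R^\vee}(\tau).
\]
\end{Theorem}

\begin{proof}
We prove the identity for all $J\in\mathbb H_S$ by induction on $r$, the case $r=0$ being trivial. Let $\mathcal D_S$ be the left-hand side minus the right-hand side.

We first show that $\mathcal D_S$ does not depend on $J$. Let $\mathcal F$ be the Fourier transform with kernel $e^{2\pi i(\lambda,\lambda')}$ and self-dual measure. On a tangent vector $\dot J\perp J$ the form $\omega$ takes the value
\[
\phi_\tau(\sigma)=-\sqrt{2v}\,\Bigl((\sigma\cdot K_\perp)(\sigma\cdot\dot J)+\frac{K_\perp\cdot\dot J}{4\pi v}\Bigr)\mathsf G_\tau(\sigma).
\]
The bracket is a Hermite polynomial of degree two on the negative definite space $J^\perp$. Compare $\phi_{-1/\tau}$ with $\mathcal F\phi_\tau$ by Gaussian integration. The prefactor $\sqrt v$ gives $|\tau|^{-1}$, the direction $J$ gives $\overline{(\tau/i)^{1/2}}$, and $J^\perp$ gives $\tau^2(\tau/i)^{(b-1)/2}$. Hence
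\be\label{fourier}
\phi_{-1/\tau}=-(\tau/i)^{\chi_S/2}\,\mathcal F\phi_\tau.
\ee
For a Schwartz function $\psi$ on $\Lambda V$ put $\Per_R\psi(w)=\sum_{\lambda\in w}\psi(\lambda)$. Poisson summation says that $\Per_R\mathcal F\psi=\sS\Per_{R^\vee}\psi$. Every function $F$ of the flux of $R_\ell^\vee$ equals $\Per_{R_\ell^\vee}\psi$ for some Schwartz function $\psi$ on $\Lambda\ell^\perp$, and then $\Theta_\ell[\phi,F]=\Per_{R^\vee}(\phi\otimes\psi)$. Using Poisson summation for $R_\ell$ and for $R$, we get
\be\label{glue}
\Theta_\ell[\mathcal F\phi,\sS F]=\Per_R\mathcal F(\phi\otimes\psi)=\sS\,\Theta_\ell[\phi,F].
\ee
The systems $R$ and $R^\vee$ have the same axes and the same numbers $|R^+\setminus R_\ell|$. So \eqref{hae}, \eqref{fourier}, \eqref{glue} and the induction hypothesis show that $\mathcal D_S$ has zero derivative along $\dot J$.

Next take $S=\Sigma_0$. The operation $\uparrow$ sends $\delta_f$ to a multiple of $\delta_f$. So $\wcZ_R$ and $\wcZ_{R^\vee}$ satisfy the boundary conditions, by Lemma \ref{lem-bdy} and \eqref{defZ}. The subgroups $fP/fQ$ and $fQ^*/fP^*$ are annihilators of each other, so $\sS$ also sends $\delta_f$ to a multiple of $\delta_f$. Thus $\mathcal D_{\Sigma_0}$ satisfies the boundary conditions, and therefore vanishes.

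Finally, at $y=1$ the theta function of a coset of $Q$ is the sum of those of the cosets of $Q'$ in it. Hence \eqref{blowF} holds for $\wcZ$ as well. Poisson summation for $\theta_a$ now gives
\[
\mathcal D_{\widehat S}(w+ae)=\theta_a(-1/\tau)\,\mathcal D_S(w).
\]
By Lemma \ref{lem-theta}, $\mathcal D_S=0$ if and only if $\mathcal D_{\widehat S}=0$. So $\mathcal D_S=0$ on every rational surface.
\end{proof}

\begin{Corollary}\label{cor-dual}
Let $G$ have an admissible root system $R$ and cocharacter lattice $Y$. Let $G^\vee$ be the group with root system $R^\vee$ and cocharacter lattice $Y^*$. Then \eqref{main} holds.
\end{Corollary}

\begin{proof}
We have $\wZ_G=(|W|\vol(Y))^{-1}\sum_{w\in\Lambda Y/\Lambda Q}\wcZ_R(w)$. The sum of $e^{2\pi i(w,w')}$ over these $w$ is $[Y:Q]^b$ for $w'\subset\Lambda Y^*$, and $0$ otherwise. So Theorem \ref{thm-dual} gives the constant $\vol(Y)^{-b}\vol(Y^*)/\vol(Y)=\vol(Y)^{-\chi_S}$.
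\end{proof}

\subsection{Example: Symplectic and orthogonal groups}

Let $G$ be simple with lacing number $n$ and long roots of square $2$. The long roots of $R^\vee$ then have square $2n$. Rescaling them to square $2$ multiplies instanton numbers by $n$. With both groups normalized in this way, \eqref{main} becomes
\[
\wZ_G(-1/n\tau)=(-1)^r\vol(Y)^{-\chi_S}(n\tau/i)^{r\chi_S/2}\,\wZ_{G^\vee}(\tau).
\]
For $Sp(2r)$ with $r\ge2$ we have $n=2$ and $Y=\sqrt2\,\bZ^r$, which gives \eqref{sp-so}. For $SO(2r)$ we have $n=1$ and $Y=\bZ^r$, so
\[
\wZ_{SO(2r)}(-1/\tau)=(-1)^r(\tau/i)^{r\chi_S/2}\,\wZ_{SO(2r)}(\tau).
\]

\subsection{Example: $SO(5)$ on the projective plane}\label{sec-so5}

Let $R=B_2$, with long roots $R'=\{\pm e_1\pm e_2\}$ and short roots $R''=\{\pm e_1,\pm e_2\}$. Both have type $A_1\times A_1$. Each of the four axes of $R$ is an axis of exactly one of them, and its coefficient in \eqref{hae} is $3$ for $R$ and $1$ for the subsystem. So the difference of the two sides of
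\[
\wcZ_R=3\,\wcZ_{R'}^\uparrow+3\,\wcZ_{R''}^\uparrow
\]
is independent of $J$. The last two paragraphs of the proof of Theorem \ref{thm-dual} show that it vanishes on every rational surface. By \eqref{hae} it is also independent of $\kappa$, so the identity holds for the holomorphic series too.

Let $h_0$ and $h_1$ be the two series of $A_1$ on $\bP^2$, which are given by \eqref{hurwitz}. We obtain
\begin{align*}
2Z_{Spin(5)}&=\tfrac34h_0(\tau)^2+\tfrac32\bigl(h_0(2\tau)^2+h_1(2\tau)^2\bigr),\\
Z_{SO(5)}&=\tfrac34\bigl(h_0(\tau)^2+h_1(\tau)^2\bigr)+\tfrac32\bigl(h_0(2\tau)+h_1(2\tau)\bigr)^2.
\end{align*}
Zagier's law is $\widehat h_j(-1/\tau)=-2^{-1/2}(\tau/i)^{3/2}\bigl(\widehat h_0+(-1)^j\widehat h_1\bigr)(\tau)$. Under $\tau\mapsto-1/2\tau$ it exchanges the two summands, and gives \eqref{sp-so} for $Spin(5)=Sp(4)$.

The only isolated element $s\ne1$ has $R_s=R'$. So for ordinary Euler characteristics the coefficient $\frac34$ is replaced by $1$. The two summands then acquire different factors, and the calculation no longer gives a duality. As a check, this predicts the constant term $(1+\frac32)/16=\frac5{32}$ for $C_R(0)$. Only the trivial bundle contributes to that term, and \eqref{defC} gives
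\[
\frac{y^{-4}}{(y^2-y^{-2})(y^4-y^{-4})}-\frac{y^{-1}}{(y-y^{-1})(y^2-y^{-2})}+\frac{3}{8(y-y^{-1})^2}\ \xrightarrow{\ y\to1\ }\ \frac5{32}.
\]

\end{document}
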